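\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linesnumbered,vlined,ruled]{algorithm2e}
\usepackage{hyperref}
\DontPrintSemicolon

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\LCS}{LCS}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\KL}{KL}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\rt}{\mathrm{root}}
\newcommand{\even}{\mathrm{even}}

\title{An approximation scheme for binary longest common subsequence\\ in almost-linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
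Computing the Longest Common Subsequence (LCS) of two strings exactly is believed to require essentially quadratic time, even over the binary alphabet. For binary strings of arbitrary lengths, He and Li beat the trivial approximation ratio $\frac12$ by a small constant in time $n^{1+\eps}$, and Mao and Rubinstein reached ratio $1-\eps$ in time $n^{2-o(1)}$. We give a randomized algorithm that finds a $(1-o(1))$-approximate LCS of any two binary strings in time $n^{1+o(1)}$. As a consequence, LCS over $q$-ary strings has a $(\frac2q-o(1))$-approximation in the same time, improving on $\frac1q+\delta$.

The proof has two parts. A sparsification lemma shows that every binary string has a subsequence, not much longer than $m$, that nearly contains all of its subsequences of length at most $m$. This reduces the problem to inputs whose LCS is only slightly sublinear. We solve those inputs, over any alphabet, by building on ideas from the recent approximation schemes of Mao and Rubinstein and of OpenAI. The proofs use neither scheme as a black box.
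\end{abstract}

\section{Introduction}

This paper gives an almost-linear time approximation scheme for the Longest Common Subsequence (LCS) of two binary strings. We write $\LCS(x,y)$ for the largest length of a string that can be obtained from each of $x$ and $y$ by deleting symbols, and $n$ for an upper bound on $|x|$ and $|y|$.

Dynamic programming finds an LCS in time $O(n^2)$, and the Strong Exponential Time Hypothesis excludes any smaller exponent \cite{ABW15,BK15}, already for binary strings \cite{BK15}. Matching only zeros or only ones achieves ratio $\frac12$ in linear time. Rubinstein and Song \cite{RS20} were the first to beat this ratio, for strings of equal length. He and Li \cite{HL23} removed the restriction on the lengths, obtaining ratio $\frac12+\delta(\eps)$ in time $O(n^{1+\eps})$, and asked for the best ratio attainable in almost-linear or truly subquadratic time. The strongest answer one could hope for is the following.

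\begin{question}\label{q:main}
Does binary LCS have a $(1-\eps)$-approximation in truly subquadratic time for every $\eps>0$? Does it have one in almost-linear time?
\end{question}

Two recent results bear on this question. Mao and Rubinstein \cite{MR26} gave a randomized $(1-\eps)$-approximation of LCS over any alphabet in time $n^2/2^{\log^{\Omega(1)}n}$, which is not truly subquadratic. A preprint of OpenAI \cite{Ope26} then gave a randomized $(1+\eps)$-approximation of \emph{edit distance} in expected time $n^{1+o(1)}$, for each fixed $\eps$. That guarantee is closely related to estimating LCS within $\eps n$, and we claim no priority for estimating an LCS of length $\Omega(n)$. It does not address shorter ones. For instance, if $|x|=o(|y|)$, then the edit distance is $(1-o(1))|y|$ whatever the strings are; this is the obstacle identified in \cite{AW21,HL23}. Substituting the new scheme into the algorithm of He and Li makes their $\delta$ independent of $\eps$, but their analysis still gives $\delta<10^{-20}$.

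We answer both parts of Question~\ref{q:main} affirmatively.

\begin{theorem}\label{thm:main}
There is a randomized algorithm that, given binary strings $x$ and $y$ of arbitrary lengths at most $n$, runs in time $n^{1+o(1)}$ and outputs a common subsequence whose length is, with high probability, at least $(1-o(1))\LCS(x,y)$. Both $o(1)$ terms are $O((\log\log n)^{-1/8})$.
\end{theorem}

The ratio and the exponent are thus both optimal up to $o(1)$. The result is purely asymptotic. Our algorithm is randomized, like those of \cite{MR26,Ope26}, whereas the theorem of \cite{HL23} is stated for a deterministic algorithm.

Our main structural tool is a sparsification lemma (Lemma~\ref{lem:sparse}). For fixed $\eps$, it shrinks a binary string to length $m\cdot\operatorname{polylog}n$ while preserving a $1-\eps$ fraction of each of its subsequences of length at most $m$. The closest earlier statement we know is due to Bringmann and Ray Chaudhury \cite{BC18}, who preserve these subsequences exactly at length $O(m^2)$. Our proof uses the idea, from Guruswami, He, and Li \cite{GHL22} and from \cite{HL23}, of classifying a binary string by the scale at which it oscillates.

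After sparsification the LCS can still be a vanishing fraction of the input length, so an additive error of $\eps n$ remains too large. The second part of the proof achieves a smaller error, over every alphabet.

\begin{theorem}\label{thm:dense}
There is a randomized algorithm that, given strings $x$ and $y$ of length at most $n$ over any alphabet, runs in time $n^{1+o(1)}$ and outputs a common subsequence whose length is, with high probability, at least
\[
(1-o(1))\LCS(x,y)-n\,e^{-(\log\log n)^2}.
\]
Both $o(1)$ terms are $O((\log\log n)^{-1/8})$.
\end{theorem}

The architecture of this algorithm has several sources. Sampling a tree built on one string while reading all of the other goes back to Andoni, Krauthgamer, and Onak \cite{AKO10}. Mao and Rubinstein \cite{MR26} showed that an optimal alignment is nearly straight at most scales and that this limits overfitting to the sample. OpenAI \cite{Ope26} refines tables of estimates over many rounds, predicts the alignment by online learning from earlier rounds, and evaluates only a few children in the current round. We follow this plan. Its implementation in \cite{Ope26} uses that moving an endpoint by one position changes the edit distance by at most one. The same is true of LCS, but the bound is too weak when the LCS is much shorter than the strings. We use instead a recurrence that treats the two outer children of each node separately, a list learner based on Clarkson's reweighting \cite{Cla95}, and an entropy argument for the sampling loss.

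For alphabets of fixed size $q\ge3$, a reduction of Akmal and Vassilevska Williams \cite{AW21} combined with \cite{HL23} gives ratio $\frac1q+\delta$ in time $O(n^{1+\eps})$. For unrestricted alphabets, ratio $n^{-o(1)}$ is attainable in linear time \cite{ANSS22,Nos21}. Theorem~\ref{thm:main} nearly doubles the former ratio.

\begin{corollary}\label{cor:q}
For every fixed $q\ge2$, the LCS of two $q$-ary strings of arbitrary lengths at most $n$ has a randomized $(\frac2q-o(1))$-approximation in time $n^{1+o(1)}$.
\end{corollary}

\section{Preliminaries}

Logarithms are natural, $a_+=\max(a,0)$, and $\lambda=\log\log n$. We assume throughout that $n$ exceeds a sufficiently large absolute constant.

\paragraph{Strings}
For a set $Z$ of positions of a string $y$, let $y_Z$ be the subsequence at those positions. To \emph{pad} $x$ and $y$ is to append copies of one new symbol to $x$ and of another to $y$. This does not change their common subsequences.

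\paragraph{Intervals}
For integers $a\le a'$, the interval $(a,a']$ is $\{a+1,\dots,a'\}$, with endpoints $a$ and $a'$. Empty intervals are allowed and keep their endpoints. We write $J<J'$ if the right endpoint of $J$ is at most the left endpoint of $J'$. An interval is \emph{$\theta$-aligned} if $\theta$ divides both endpoints.

\paragraph{Probability}
We write $\Ent$ for Shannon entropy and $\KL$ for relative entropy, and use three standard facts. By Hoeffding's inequality, the average of $k$ independent variables in $[0,H]$ is more than $\gamma H$ from its mean with probability at most $2e^{-2k\gamma^2}$. By Pinsker's inequality, $\KL(\alpha\|\alpha')\ge\frac12\|\alpha-\alpha'\|_1^2$. Finally, a random nonnegative integer $X$ satisfies
\begin{equation}\label{eq:gibbs}
\Ent(X)\le 1+\E X,
\end{equation}
because its relative entropy with respect to the distribution $(2^{-i-1})_{i\ge0}$ is nonnegative.

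\paragraph{Algorithms}
We use a word RAM with $O(\log n)$-bit words that can draw a uniform integer from a given range. Each symbol fits in a word. \emph{With high probability} means with probability at least $1-n^{-c}$, for any constant $c$ fixed in advance.

\section{Proof sketch}

For binary strings, counting zeros and ones gives a number $m$ with $m/2\le\LCS(x,y)\le m$. We first shrink both strings to length not much more than $m$.

Let $z$ be an unknown subsequence of $y$ of length at most $m$, and let $\ell$ be the smallest scale at which it oscillates significantly. If $y$ oscillates often at scale $\ell$, then $O(m/\ell)$ of those oscillations suffice to hold almost all of $z$. If not, we can afford to keep $\ell$ zeros and $\ell$ ones from every such oscillation, and these hold a constant fraction of $z$. Trying all scales gives $O(m\log n)$ positions into which a constant fraction of any $z$ can be moved. A stopping-time argument boosts this fraction to $1-\eps$.

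Next we estimate the LCS of the shortened strings. Build a $b$-ary tree of height $d$ on $x$. Each node has a table estimating its LCS with intervals of $y$. An entry is obtained by splitting the interval among the children and adding their entries. The tables start at zero and increase over $T$ rounds. In round $j$ a node may read the tables of all children from round $j-1$, but those of only $b^{o(1)}$ children from round $j$. If $T=o(d)$, the root then depends on only $n^{o(1)}$ nodes.

A node that simply waited for its children would delay every value by one round, and $d$ rounds would be needed. We show that the average delay per level is only $o(1)$ rounds. There are two causes of delay.

First, a small sample of children can evaluate only a short list of splits. We choose the list so that, in all but about $b$ rounds, some listed split is as good as the optimal one. In the remaining rounds we fall back on splitting the interval evenly. At most nodes this loses only an $O(1/b^2)$ fraction of the value, so the resulting delay is about $1/b$.

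Second, the sample misses an increase that is concentrated on few children. In that case, the round in which a unit of value arrives carries information about which child it came from, so the entropy of the arrival time grows on passing to the parent. This entropy is at most $\log(T+1)$, and small delays cannot decrease it quickly. Hence concentrated increases are rare.

\section{Sparsification Lemma}

The later sections use only the statement of Lemma~\ref{lem:sparse}.

\subsection{Sparsification Lemma statement}

\begin{lemma}[Sparsification Lemma]\label{lem:sparse}
Given a binary string $y$ of length at most $n$, an integer $m\ge1$, and $\eps\in(0,1)$, one can compute deterministically, in time $O(\eps^{-3}n\log^2n)$, a subsequence $y'$ of $y$ such that:
\begin{enumerate}
\item $|y'|\le m\cdot(\eps^{-1}\log n)^{O(\eps^{-3})}$.
\item Every subsequence $z$ of $y$ with $|z|\le m$ satisfies $\LCS(z,y')\ge(1-\eps)|z|$.
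\end{enumerate}
\end{lemma}

\subsection{Capturing a constant fraction}

The next lemma moves a constant fraction of a subsequence into a small fixed set. Almost all of the remainder stays embedded in the string, which lets us iterate.

\begin{lemma}\label{lem:weak}
Given a binary string $s$ of length at most $n$ and an integer $\beta\ge0$, one can compute in time $O(|s|\log n)$ a set $W(s,\beta)$ of $O(\beta\log n)$ positions with the following property. For every $\eta\in(0,\frac12]$ and every set $Z$ of at most $\beta$ positions, there is a set $Z'$ such that $s_{Z'}$ is a subsequence of $s_Z$ and $P=|Z'\cap W(s,\beta)|$ satisfies
\[
P\ge\frac{\eta^2}{2}|Z|\qquad\text{and}\qquad |Z|-|Z'|\le2\eta P.
\]
\end{lemma}

\begin{proof}
Partition $s$ into \emph{$\ell$-blocks} by scanning from the left and closing the current block as soon as it has at least $\ell$ zeros and at least $\ell$ ones. (For $\ell=1$ this is H\'ebrard's arch factorization \cite{Heb91}.) Blocks closed in this way are \emph{complete}, and there may be one incomplete block at the end. In every $\ell$-block some bit occurs at most $\ell$ times. Fix such a bit and call it the \emph{minority} bit of the block, and call the other the \emph{majority} bit.

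For each power of two $\ell<2\min(\beta,|s|)$, consider the first $N_\ell=\lceil3\beta/\ell\rceil$ of the $\ell$-blocks. In each, mark the first $\ell$ zeros and the first $\ell$ ones, or as many as exist. This marks at most $2\ell N_\ell\le10\beta$ positions for each $\ell$. Let $W(s,\beta)$ be the set of all marked positions.

Let $Z$ be nonempty, and put $\phi(\ell)=\sum_B\min(|Z\cap B|,\ell)$, summing over the $\ell$-blocks $B$. Fix the smallest power of two $\ell$ with $\phi(\ell)\ge\eta|Z|$. Since $\phi(\ell')=|Z|$ for all $\ell'\ge|Z|$, we have $\ell<2|Z|$, so this scale was used in the marking.

\paragraph{Case 1. There are at least $N_\ell$ complete $\ell$-blocks.}
If $\ell=1$, embed each bit of $s_Z$ at a marked position of its own block. Otherwise, remove from each $(\ell/2)$-block $B$ exactly $\min(|Z\cap B|,\ell/2)$ elements of $Z$, including all that carry the minority bit. This removes $\phi(\ell/2)<\eta|Z|$ elements. What remains is constant on each $(\ell/2)$-block, and meets at most $\phi(\ell/2)/(\ell/2)\le2\eta|Z|/\ell$ of them. It can therefore be cut into at most $|Z|/\ell+2\eta|Z|/\ell\le N_\ell$ constant pieces of length at most $\ell$. Embed the $i$th piece in the marked positions of the $i$th $\ell$-block. In either case $P=|Z'|\ge(1-\eta)|Z|$, which gives both inequalities.

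\paragraph{Case 2. There are fewer than $N_\ell$ complete $\ell$-blocks.}
Now the marking was applied to every $\ell$-block, and we treat each block $B$ separately. Suppose $Z\cap B$ has $u$ minority positions and $v$ majority positions. All $u$ minority positions are marked. If $u\ge\eta\min(v,\ell)$, keep $Z\cap B$. Otherwise replace it by the first $v$ majority positions of $B$. At least $\min(v,\ell)$ of these are marked, and we lose $u<\eta\min(v,\ell)$ elements. Either way, the number of marked positions used in $B$ is at least
\[
\max\bigl(u,\eta\min(v,\ell)\bigr)\ge\frac\eta2\min(u+v,\ell),
\]
and the loss in $B$ is at most $\eta$ times the number of marked positions used. Summing over $B$ gives $P\ge\frac\eta2\phi(\ell)\ge\frac{\eta^2}2|Z|$ and $|Z|-|Z'|\le\eta P$.
\end{proof}

\subsection{Proof of the Sparsification Lemma}

\begin{proof}[Proof of Lemma~\ref{lem:sparse}]
Let $\eta=\eps/5$, $c=\eta^2/4$, and $r=\lceil1/(c\eta)\rceil$. Halve the positions of $y$ repeatedly to get a binary tree of intervals, of depth $O(\log n)$, whose leaves are singletons. Write $\widehat J$ for the parent of $J$. Starting with $S_0=\emptyset$, define sets of positions of $y$ by
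\[
S_{i+1}=S_i\cup\bigcup_J W(y_J,\beta_{i,J}),\qquad
\beta_{i,J}=\begin{cases}m&\text{if $J$ is the root,}\\ \lfloor|S_i\cap\widehat J|/c\rfloor&\text{otherwise,}\end{cases}
\]
where $J$ ranges over the tree. Output $y'=y_{S_r}$. Each step takes time $O(n\log^2n)$ and gives $|S_{i+1}|=O(m\log n+c^{-1}|S_i|\log^2n)$. Since $r=O(\eps^{-3})$, the runtime and item 1 follow.

For item 2, write $z=y_{Z_0}$. We construct sets $Z_1,\dots,Z_r$ such that $y_{Z_{i+1}}$ is a subsequence of $y_{Z_i}$, using a stopping rule of Calder\'on--Zygmund type. Given $Z_i$, call a tree interval $J$ \emph{crowded} if $|S_i\cap J|<c|Z_i\cap J|$. The maximal crowded intervals are disjoint. They cover $Z_i\setminus S_i$, since each element of that set is a crowded singleton. Each of them satisfies $|Z_i\cap J|\le\beta_{i,J}$: for the root this is $|Z_i|\le m$, and otherwise it holds because $\widehat J$ is not crowded.

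Obtain $Z_{i+1}$ by applying Lemma~\ref{lem:weak} to $Z_i\cap J$ inside each maximal crowded $J$, leaving the rest of $Z_i$ unchanged. The resulting numbers $P_J$ satisfy $P_J\ge2c|Z_i\cap J|>2|S_i\cap J|$. With $a_i=|Z_i\cap S_i|$, we get
\[
a_{i+1}-a_i\ge\frac12\sum_JP_J\ge c|Z_i\setminus S_i|,
\qquad
|Z_i|-|Z_{i+1}|\le2\eta\sum_JP_J\le4\eta(a_{i+1}-a_i).
\]
We have $0\le a_i\le|z|$ for all $i$. The second chain of inequalities therefore gives $|Z_i|\ge(1-4\eta)|z|$ for all $i$, and the first gives an $i<r$ with $|Z_i\setminus S_i|\le\eta|z|$. For this $i$, the string $y_{Z_i\cap S_i}$ is a common subsequence of $z$ and $y'$ of length at least $(1-5\eta)|z|$.
\end{proof}

\section{Almost-linear time algorithm}\label{sec:alg}

This section estimates the length of the LCS. Section~\ref{sec:together} turns the estimates into a subsequence.

\begin{theorem}\label{thm:estimate}
Given strings $x,y$ of length at most $n$ over any alphabet, with $L=\LCS(x,y)$, one can compute in time $n^{1+O(\lambda^{-1/4})}$ a number $\widehat L$ such that, with probability at least $2/3$,
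\[
|\widehat L-L|\le O(\lambda^{-1/4})L+ne^{-\lambda^3}.
\]
\end{theorem}

\subsection{Parameters and notation conventions}

We use the following parameters.
\begin{itemize}
\item $b=\lceil e^{\lambda/20}\rceil$ is the branching factor, and $d=\lceil\log_bn\rceil$ is the height of the tree.
\item $T=\lceil d\lambda^{-1/4}\rceil$ is the number of rounds.
\item $Q$, the least power of $b$ that is at least $e^{3\lambda^3}$, controls the discretization.
\item With $C=\lceil e^{\sqrt\lambda}\rceil$, the sample size is $k=C^5$ and the sampling tolerance is $\gamma=C^{-2}$.
\end{itemize}
Thus $d=\Theta(\lambda^{-1}\log n)$, $b^{19}\le d\le Q^{1/10}$, and $\log Q=O(\lambda^3)=o(C)$.

\paragraph{The tree}
Pad both strings to length $N=b^d\le bn$, and identify the positions of $x$ with the leaves of the complete $b$-ary tree. A node $v$ of height $h$ corresponds to a substring $x_v$ of length $b^h$. Its children are written $v1,\dots,vb$, so that $v11$ is its leftmost grandchild. The indices $2,\dots,b-1$ are \emph{inner}. Every internal node independently draws a multiset $S_v$ of $k$ independent uniform inner indices, which it uses in all rounds.

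\paragraph{Windows and tables}
Let $\theta_h=\max(1,b^h/Q)$, and note that $\theta_{h-1}$ divides $\theta_h$. An \emph{$h$-window} is a $\theta_h$-aligned subinterval of $(0,N]$ of length at most $Qb^h$. This length is at most $Q^2\theta_h$.

A node $v$ of height $h$ has an entry $F^v_j(J)$ for each round $0\le j\le T$ and each $h$-window $J$, meant to estimate $\LCS(x_v,y_J)$. An internal node also has entries $G^v_j(J)$, which account only for its inner children. All entries in round $0$ are zero, and we set $F^v_j(J)=0$ when $J$ is too long to be an $h$-window. For a leaf $v$, a $0$-window $J$, and $j\ge1$, the entry $F^v_j(J)$ is $1$ if $x_v$ occurs in $y_J$ and $0$ otherwise.

\paragraph{Splits}
Fix a node $v$ of height $h\ge1$ and an $h$-window $J$. A \emph{split} $\pi=(\pi_2,\dots,\pi_{b-1})$ is a partition of $J$ into consecutive, possibly empty, $\theta_h$-aligned intervals. There are at most $(Q^2+1)^b\le Q^{3b}$ splits. The \emph{even split} $\pi^{\even}$ cuts $J$ into $b-2$ equal parts and rounds each cut point to the nearest multiple of $\theta_h$, breaking ties downward. A \emph{threshold} is a number $H=ab^{h-1}/Q$ with $a\in\{0,\dots,Q\}$. Define
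\begin{align}
D_{j,i}(\pi,H)&=\min\bigl(H,\ F^{vi}_j(\pi_i)-F^{vi}_{j-1}(\pi_i)\bigr),\notag\\
V_j(\pi,H)&=\sum_{i=2}^{b-1}F^{vi}_{j-1}(\pi_i)+\sum_{i=2}^{b-1}D_{j,i}(\pi,H)
=\sum_{i=2}^{b-1}\min\bigl(F^{vi}_j(\pi_i),\ F^{vi}_{j-1}(\pi_i)+H\bigr),\label{eq:V}\\
\widetilde V_j(\pi,H)&=\sum_{i=2}^{b-1}F^{vi}_{j-1}(\pi_i)+\frac{b-2}{k}\sum_{i\in S_v}D_{j,i}(\pi,H)-\gamma bH.\notag
\end{align}
So $V_j$ is the value of a split when each child's latest increase is capped at $H$, and $\widetilde V_j$ is a cautious estimate of it from the sample.

In round $j$, the pair $(v,J)$ evaluates a list $\cL_j$ of splits. A split $\pi$ \emph{wins round $j$} if there is a threshold $H$ such that $V_j(\pi,H)>V_j(\pi',H)$ for all $\pi'\in\cL_j$. Let $\mu_j(\pi)$ be the number of rounds among $1,\dots,j$ that $\pi$ wins. The dependence of all these objects on $(v,J)$ is left implicit.

\begin{algorithm}[ht]
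\caption{$\mathsf{Round}(v,j)$, for a node $v$ of height $h\ge1$ and $1\le j\le T$}\label{alg:round}
\For{each $h$-window $J$}{
  $\cL_j\gets$ the even split of $J$, together with $T(Q+1)$ splits of $J$ drawn independently with probabilities proportional to $2^{\mu_{j-1}(\pi)}$\;
  $A\gets$ the maximum of $\widetilde V_j(\pi,H)$ over $\pi\in\cL_j$ and thresholds $H$\;
  $G^v_j(J)\gets\min\bigl(b^h,\max(G^v_{j-1}(J),A)\bigr)$\;
}
\For{each $h$-window $J$}{
  $F^v_j(J)\gets$ the maximum of $F^{v1}_j(J')+G^v_j(J'')+F^{vb}_j(J''')$ over $\theta_h$-aligned subintervals $J'<J''<J'''$ of $J$\label{line:F}\;
}
\end{algorithm}

Algorithm~\ref{alg:round} defines the remaining entries, and the output is $\widehat L=F^{\rt}_T((0,N])$. By induction on the height, all entries are nonnegative and nondecreasing in $j$. In particular $0\le D_{j,i}(\pi,H)\le H$. The analysis refers to the tables of all nodes in all rounds, but we compute only those on which the output depends.

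\subsection{Runtime}

Call the edge from $v$ to $vi$ \emph{fresh} if $i\in S_v\cup\{1,b\}$, and \emph{stale} otherwise. Round $j$ at $v$ needs the earlier rounds at $v$ and at all of its children; these determine $\mu_{j-1}$. It needs round $j$ only across fresh edges. So a node with $s$ stale edges above it is needed only in rounds up to $T-s$, and not at all if $s\ge T$.

A needed node is specified by its depth, the locations of the stale edges above it, and a choice of child at every step. The number of needed nodes is therefore at most
\[
(d+1)\,2^d(k+2)^d\,b^T=\exp\bigl(O(d\sqrt\lambda+T\lambda)\bigr)=n^{O(\lambda^{-1/4})}.
\]
We generate these nodes from the root and fill in their tables from the bottom up. Each has $O(TNQ^2)$ entries, and exhaustive enumeration computes an entry in $Q^{O(b)}=\exp(O(\lambda^3\log^{1/20}n))$ operations. Entries are at most $2N$ and have denominators dividing $QC^2k^d$, and the weights of all splits sum to at most $2^TQ^{3b}$. Hence all numbers have $O(\log n)$ bits, and the total time is $n^{1+O(\lambda^{-1/4})}$.

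\subsection{Correctness proof, high level overview}

Since $2N/\sqrt Q\le ne^{-\lambda^3}$, Theorem~\ref{thm:estimate} follows once we show that each of
\begin{align}
\widehat L&\le L+N/\sqrt Q,\label{eq:upper}\\
\widehat L&\ge(1-O(\lambda^{-1/4}))L-2N/\sqrt Q\label{eq:lower}
\end{align}
holds with probability at least $0.9$. We first analyze the samples and the lists, and then prove \eqref{eq:upper}. Sections~\ref{ssec:reference} and~\ref{ssec:lower} prove \eqref{eq:lower}.

\begin{definition}
Let $v$ have height $h\ge1$ and let $J$ be an $h$-window. The pair $(v,J)$ is \emph{good} if
\begin{equation}\label{eq:good}
V_j(\pi,H)-2\gamma bH\le\widetilde V_j(\pi,H)\le V_j(\pi,H)
\end{equation}
for all $1\le j\le T$, all $\pi\in\cL_j$, and all thresholds $H$. Otherwise it is \emph{bad}.
\end{definition}

\begin{lemma}\label{lem:sample}
Any $t$ fixed pairs with distinct nodes of the same height are all bad with probability at most $Q^{-7t}$. A pair with an empty window is always good.
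\end{lemma}

\begin{proof}
Condition on all randomness at smaller heights and on all lists at this height. The lists are defined through $V$, not $\widetilde V$, so the samples $S_v$ at this height remain independent and uniform. By Hoeffding's inequality, each instance of \eqref{eq:good} fails with probability at most $2e^{-2k\gamma^2}=2e^{-2C}$. A pair has at most $Q^3$ instances, and $2Q^3e^{-2C}\le Q^{-7}$. The events for distinct nodes are conditionally independent. For the last claim, all entries at empty windows are zero by induction, so all $D_{j,i}$ vanish.
\end{proof}

\begin{lemma}\label{lem:list}
For each fixed pair $(v,J)$ and each fixed split $\pi^*$ of $J$, we have $\E\mu_T(\pi^*)=O(b\lambda^3)$.
\end{lemma}

\begin{proof}
We use the reweighting argument of \cite{Cla95}. Condition on the children's tables, which fixes every $V_j$. Let $\Omega_j=\sum_\pi2^{\mu_j(\pi)}$. Given the lists before round $j$, imagine drawing one more split from the distribution used in round $j$. For a fixed $H$, by symmetry, its value strictly exceeds those of all $T(Q+1)$ actual draws with probability at most $1/(T(Q+1)+1)$. There are $Q+1$ thresholds, so it wins round $j$ with probability at most $1/T$. This probability is the expected fraction of $\Omega_{j-1}$ that is doubled. Hence
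\[
\E\,2^{\mu_T(\pi^*)}\le\E\,\Omega_T\le(1+1/T)^TQ^{3b}\le eQ^{3b},
\]
and Jensen's inequality finishes the proof.
\end{proof}

There are too many pairs for a union bound to exclude bad ones. It suffices that no alignment can pass through many of them.

\begin{lemma}
Inequality \eqref{eq:upper} holds with probability at least $0.9$.
\end{lemma}

\begin{proof}
An \emph{$h$-chain} is a sequence of bad pairs $(v_1,J_1),\dots,(v_t,J_t)$ in which the nodes are distinct, have height $h$, and appear from left to right, and $J_1<\dots<J_t$. Let $t_h(v,J)$ be the largest length of an $h$-chain with nodes in the subtree of $v$ and windows inside $J$. We claim that
\begin{equation}\label{eq:sound}
F^v_j(J)\le\LCS(x_v,y_J)+\sum_{h\ge1}b^h\,t_h(v,J).
\end{equation}
This is clear for leaves. Let $v$ have height $h\ge1$, and let $J',J'',J'''$ attain the maximum in Line~\ref{line:F}. If $(v,J'')$ is bad, then $G^v_j(J'')\le b^h=b^ht_h(v,J)$. If it is good, then \eqref{eq:good}, \eqref{eq:V}, and monotonicity in $j$ give $G^v_j(J'')\le\sum_iF^{vi}_j(\pi_i)$ for some split $\pi$ of $J''$. In both cases, apply the inductive hypothesis to the entries of the children that appear. Their intervals are disjoint and ordered, so their common subsequences can be concatenated, and so can their chains at each height. This proves \eqref{eq:sound}.

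Fix $h$, and let $n_h=N/b^h$ and $t=\lfloor n_h/Q\rfloor+1$. A potential $h$-chain of length $t$ has nonempty windows. It is specified by $t$ of the $n_h$ nodes, $t$ of at most $Qn_h$ left endpoints, and one of at most $Q^2$ lengths for each window. By Lemma~\ref{lem:sample}, such a chain exists with probability at most
\[
\binom{n_h}{t}\binom{Qn_h}{t}Q^{2t}Q^{-7t}\le\bigl(eQ\cdot eQ^2\cdot Q^{-5}\bigr)^t\le e^2/Q^2.
\]
So with probability at least $1-e^2d/Q^2\ge0.9$, the sum in \eqref{eq:sound} at the root is at most $dN/Q\le N/\sqrt Q$.
\end{proof}

\subsection{The reference alignment}\label{ssec:reference}

Fix a matching between $x$ and $y$ that realizes the LCS. We assign an interval $J_v$ to each node, working down from $J_{\rt}=(0,N]$ and discarding some matched pairs. Throughout, the surviving pairs under $v$ have their $y$-positions in $J_v$. At a node $v$ of height $h$, do the following.
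\begin{enumerate}
\item If $|J_v|>Qb^h/2$, discard all pairs under $v$.
\item If $h\ge1$, cut $J_v$ into $b$ consecutive intervals, the $i$th containing the $y$-positions of the surviving pairs under $vi$. Round the cut points down to multiples of $\theta_h$ to obtain $J_{v1},\dots,J_{vb}$, and discard the pairs that a cut point has moved across.
\end{enumerate}
The intervals at each height partition $(0,N]$. So the first step applies to at most $2N/(Qb^h)$ nodes of height $h$ and discards at most $2N/Q$ pairs there. The second discards at most $\theta_h-1\le b^h/Q$ pairs per cut point, and so at most $bN/Q$ pairs per height.

Let the \emph{weight} $w_v$ be the number of pairs under $v$ that survive the whole process, and let $w=w_{\rt}$. Then
\begin{equation}\label{eq:w}
w\ge L-(d+1)(b+2)N/Q\ge L-N/\sqrt Q.
\end{equation}
If $w<N/\sqrt Q$, then \eqref{eq:lower} follows from $\widehat L\ge0$. We assume from now on that $w\ge N/\sqrt Q$.

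If $v$ has height $h$ and $w_v>0$, then $J_v$ is an $h$-window. If $v$ is also internal, then $M_v=J_{v2}\cup\dots\cup J_{v(b-1)}$ is an $h$-window, with the \emph{reference split} $\pi^*=(J_{v2},\dots,J_{v(b-1)})$. None of these objects is random.

\begin{definition}
An internal node $v$ with $w_v>0$ is \emph{straight} if, for all $1\le i\le b$, both $w_{vi}/w_v$ and $|J_{vi}|/|J_v|$ are within $b^{-5}$ of $1/b$. No other node is straight. A node is \emph{regular} if it, its children, and its grandchildren are all straight, and \emph{irregular} otherwise.
\end{definition}

The internal nodes have total weight $dw$. The next lemma, a relative-entropy form of the deviation bound of \cite{MR26}, shows that almost all of this weight is regular.

\begin{lemma}\label{lem:regular}
The irregular nodes have total weight $O(b^{12}\lambda^3w)$.
\end{lemma}

\begin{proof}
For an internal $v$ with $w_v>0$, consider the distributions $\alpha_v=(w_{vi}/w_v)_i$ and $\alpha'_v=(|J_{vi}|/|J_v|)_i$, and let $\nu$ be uniform on $\{1,\dots,b\}$. Telescoping along the paths to the $w$ leaves $u$ of weight one gives
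\[
\sum_vw_v\KL(\alpha_v\|\nu)=w\log\frac Nw,\qquad
\sum_vw_v\KL(\alpha_v\|\alpha'_v)=\sum_u\log\frac{N}{w|J_u|}\le w\log\frac Nw.
\]
If $v$ is not straight, then $\|\alpha_v-\nu\|_1$ or $\|\alpha_v-\alpha'_v\|_1$ is at least $b^{-5}/2$. By Pinsker's inequality, one of its two relative entropies is at least $b^{-10}/8$. Since $N/w\le Q$, the nodes that are not straight, leaves included, have total weight at most $16b^{10}w\log Q+w$.

Charge each irregular $v$ of positive weight to a closest node $u$ in its subtree that is not straight. Then $u$ is at most two levels below $v$, and all earlier nodes on the path from $v$ to $u$ are straight. Hence $w_v\le4b^2w_u$. Each $u$ is charged at most three times.
\end{proof}

We now define the amount $g^v_j$ of the weight of $v$ that has arrived by round $j$. Set $g^v_j=0$ if $j=0$ or $w_v=0$. Otherwise, for $1\le j\le T$, set $g^v_j=1$ at a leaf, and at an internal node set
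\begin{equation}\label{eq:g}
g^v_j=g^{v1}_j+\min\Bigl(G^v_j(M_v),\ \sum_{i=2}^{b-1}g^{vi}_j\Bigr)+g^{vb}_j.
\end{equation}
Induction on the height, using the triple $J_{v1},M_v,J_{vb}$ in Line~\ref{line:F}, shows that
\begin{equation}\label{eq:gF}
0=g^v_0\le g^v_1\le\dots\le g^v_T\le w_v\qquad\text{and}\qquad g^v_j\le F^v_j(J_v).
\end{equation}
At a regular node, the even split does nearly as well as the reference split in every round. This is the reason for treating the outer children separately.

\begin{lemma}\label{lem:even}
Let $v$ be regular and let $\pi^{\even}$ be the even split of $M_v$. For every inner $i$ and every $0\le j\le T$,
\[
F^{vi}_j(\pi^{\even}_i)\ge g^{vi}_j-3w_{vi}/b^2.
\]
\end{lemma}

\begin{proof}
Let $h\ge3$ be the height of $v$, and write $u=vi$ and $J=\pi^{\even}_i$. Each part of the reference split has length within $2b^{-5}|J_v|$ of $|M_v|/(b-2)$. So each reference cut point is within $2b^{-4}|J_v|$ of the corresponding unrounded even cut point. Since it is a multiple of $\theta_h$, it is within $4b^{-4}|J_v|$ of the rounded one.

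By regularity, $J_{u11}$ and $J_{ubb}$ have length at least $|J_v|/(2b^3)>4b^{-4}|J_v|$. Thus $J$ contains $J_u\setminus(J_{u11}\cup J_{ubb})$. Also $|J|\le2|J_u|\le Qb^{h-1}$, so $J$ is an $(h-1)$-window.

The interval $J'=J\cap J_{u1}$ is $\theta_{h-1}$-aligned, is an $(h-2)$-window, and contains $M_{u1}$ and $J_{u1b}$. Apply Line~\ref{line:F} at the node $u1$ to these two intervals, preceded by an empty one. By \eqref{eq:g} and \eqref{eq:gF},
\[
F^{u1}_j(J')\ge G^{u1}_j(M_{u1})+F^{u1b}_j(J_{u1b})\ge g^{u1}_j-w_{u11}.
\]
Symmetrically, $J'''=J\cap J_{ub}$ satisfies $F^{ub}_j(J''')\ge g^{ub}_j-w_{ubb}$. Applying Line~\ref{line:F} at $u$ to $J',M_u,J'''$ now gives $F^u_j(J)\ge g^u_j-w_{u11}-w_{ubb}$. Finally, $w_{u11}+w_{ubb}\le3w_u/b^2$ because $u$, $u1$, and $ub$ are straight.
\end{proof}

\subsection{Proof of (\ref{eq:lower})}\label{ssec:lower}

In this subsection, sums over $v$ range over internal nodes of positive weight. Define the \emph{delay} at $v$ and the total delay by
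\[
U_v=\sum_{j=1}^T\Bigl(\sum_{i=1}^bg^{vi}_j-g^v_j\Bigr)=\sum_{j=1}^T\Bigl(\sum_{i=2}^{b-1}g^{vi}_j-G^v_j(M_v)\Bigr)_+,\qquad U=\sum_vU_v.
\]
The first expression telescopes over the tree, so
\begin{equation}\label{eq:delay}
U=\sum_{j=1}^T(w-g^{\rt}_j)\ge T(w-g^{\rt}_T).
\end{equation}
Our goal is to show that $\E U=O(dw/\sqrt\lambda)$.

Put $g^u_{T+1}=w_u$ for every node $u$. For $1\le j\le T+1$, let $\Delta^u_j=g^u_j-g^u_{j-1}$ and $\bar\Delta^v_j=\sum_{i=1}^b\Delta^{vi}_j$. Define
\[
\cI_v=\sum_{i=1}^b\sum_{j=1}^{T+1}\Delta^{vi}_j\log\frac{\Delta^{vi}_j}{e^v_{ij}},\qquad\text{where }e^v_{ij}=\frac{w_{vi}}{w_v}\bar\Delta^v_j,
\]
omitting terms with $\Delta^{vi}_j=0$. Then $\cI_v/w_v$ is the mutual information between $i$ and $j$ under the distribution $\Delta^{vi}_j/w_v$, so $\cI_v\ge0$. It measures how unevenly the increases in each round are spread over the children.

\begin{lemma}\label{lem:node}
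Suppose that $v$ has height $h$ and $(v,M_v)$ is good. Let $\mu_v$ be the number of rounds won by its reference split. Then $U_v\le(1+\mu_v)w_v$. If $v$ is regular, then also
\[
U_v\le\frac{\cI_v}{\log C}+\Bigl(\frac4C+\frac{3\mu_v}{b^2}\Bigr)w_v+\frac{2Tb^h}{Q}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:V} and \eqref{eq:gF}, for every threshold $H$,
\[
V_j(\pi^*,H)\ge\sum_{i=2}^{b-1}\min(g^{vi}_j,\ g^{vi}_{j-1}+H)=\sum_{i=2}^{b-1}\bigl(g^{vi}_j-(\Delta^{vi}_j-H)_+\bigr).
\]
If $\pi^*$ does not win round $j$, then for each $H$ some listed split satisfies the same bound. The cap $b^h$ on $G^v_j$ causes no delay, since $\sum_ig^{vi}_j\le b^h$. So by \eqref{eq:good}, for every $H$, the $j$th term of $U_v$ is at most
\begin{equation}\label{eq:term}
\sum_{i=1}^b(\Delta^{vi}_j-H)_++2\gamma bH.
\end{equation}
With $H=0$ this is $\bar\Delta^v_j$, and these numbers sum to at most $w_v$. A round that $\pi^*$ wins contributes at most $w_v$. This proves the first claim.

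Now let $v$ be regular. The even split is always listed. By Lemma~\ref{lem:even}, applied to rounds $j-1$ and $j$, the bound \eqref{eq:term} remains valid in a round that $\pi^*$ wins if we add $3w_v/b^2$. These additions total $3\mu_vw_v/b^2$.

In round $j$, use the least threshold $H_j\ge\min(b^{h-1},2C\bar\Delta^v_j/b)$. Then $H_j\le2C\bar\Delta^v_j/b+b^{h-1}/Q$, so
\[
\sum_{j=1}^T2\gamma bH_j\le\frac{4w_v}{C}+\frac{2Tb^h}{Q}.
\]
Since $\Delta^{vi}_j\le b^{h-1}$ and $w_{vi}/w_v\le2/b$, we also have $(\Delta^{vi}_j-H_j)_+\le(\Delta^{vi}_j-Ce^v_{ij})_+$. The function $\psi(t)=t\log t-t+1$ is nonnegative and convex, with $\psi'(C)=\log C$. Hence $\psi(t)\ge(t-C)_+\log C$, and
\[
\sum_{i,j}(\Delta^{vi}_j-Ce^v_{ij})_+\le\frac1{\log C}\sum_{i,j}e^v_{ij}\,\psi\bigl(\Delta^{vi}_j/e^v_{ij}\bigr)=\frac{\cI_v}{\log C}.
\]
Here the sums run over $1\le i\le b$ and $1\le j\le T+1$ with $e^v_{ij}>0$; for the other indices $\Delta^{vi}_j=0$. The equality uses $\sum e^v_{ij}=\sum\Delta^{vi}_j=w_v$. Adding the three contributions proves the second claim.
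\end{proof}

\begin{lemma}\label{lem:entropy}
For every outcome of the algorithm's random choices, $\sum_v\cI_v\le U+2dw$.
\end{lemma}

\begin{proof}
Fix the outcome. For a node $u$ of positive weight, let $\tau_u$ take the value $j\in\{1,\dots,T+1\}$ with probability $\Delta^u_j/w_u$. For internal $v$, define $\bar\tau_v$ in the same way from $\bar\Delta^v_j/w_v$. Then
\[
\cI_v=w_v\Ent(\bar\tau_v)-\sum_{i:\,w_{vi}>0}w_{vi}\Ent(\tau_{vi}).
\]
The distribution functions of $\tau_v$ and $\bar\tau_v$ are $g^v_j/w_v$ and $\sum_ig^{vi}_j/w_v$, and the first is at most the second. So the two variables can be coupled with $\tau_v\ge\bar\tau_v$, and their difference has mean $U_v/w_v$. By \eqref{eq:gibbs},
\[
\Ent(\bar\tau_v)\le\Ent(\tau_v)+\Ent(\tau_v-\bar\tau_v)\le\Ent(\tau_v)+1+U_v/w_v.
\]
Substitute this and sum over $v$. The entropies telescope, and they vanish at the leaves. We obtain $\sum_v\cI_v\le w\Ent(\tau_{\rt})+dw+U$, and $\Ent(\tau_{\rt})\le\log(T+1)\le d$.
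\end{proof}

\begin{lemma}
Inequality \eqref{eq:lower} holds with probability at least $0.9$.
\end{lemma}

\begin{proof}
Use Lemma~\ref{lem:node} when $(v,M_v)$ is good, and $U_v\le Tw_v$ when it is bad. Together with Lemma~\ref{lem:entropy}, this gives
\[
U\le\frac{U+2dw}{\log C}+\sum_v\Bigl(\frac4C+\frac{3\mu_v}{b^2}\Bigr)w_v+\frac{2TdN}{Q}
+\sum_{v\text{ irregular}}(1+\mu_v)w_v+\sum_{(v,M_v)\text{ bad}}Tw_v.
\]
Move $U/\log C$ to the left side and take expectations. By Lemmas~\ref{lem:sample}, \ref{lem:list}, and~\ref{lem:regular}, and since $w\ge N/\sqrt Q$,
\[
\E U=O\Bigl(\frac1{\log C}+\frac1C+\frac{\lambda^3}{b}+\frac{T}{\sqrt Q}+\frac{b^{13}\lambda^6}{d}+\frac{T}{Q^7}\Bigr)\,dw=O\Bigl(\frac{dw}{\sqrt\lambda}\Bigr).
\]
By \eqref{eq:delay} and $T\ge d\lambda^{-1/4}$, the nonnegative variable $w-g^{\rt}_T$ has mean $O(\lambda^{-1/4})w$. Markov's inequality and \eqref{eq:gF} give $\widehat L\ge g^{\rt}_T\ge(1-O(\lambda^{-1/4}))w$ with probability at least $0.9$. Now apply \eqref{eq:w}.
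\end{proof}

This completes the proof of Theorem~\ref{thm:estimate}.

\section{Putting it all together}\label{sec:together}

We first recover a subsequence from the estimates, using a recursion shallow enough that the errors stay small.

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
Let $r=\lceil\lambda^{1/8}\rceil$. Let $B$ and $K$ be the least powers of two with $B\ge n^{1/r}$ and $K\ge e^{2\lambda^2}$, so that $K$ divides $B$. Pad the strings to length $N=B^r\le2^rn$.

For $t=B^r,B^{r-1},\dots,B$ in turn, we cut $x$ into blocks of length $t$ and assign to each block a $(t/K)$-aligned interval of $y$ of length at most $Kt$. These intervals are disjoint and in the same order as the blocks. The \emph{value} of an assignment is the sum, over the blocks, of the LCS of the block with its interval. The first assignment gives all of $y$ to the single block, and has value $\LCS(x,y)$.

To pass from $Bt$ to $t$, consider a block with interval $J$. For each of its $B$ sub-blocks and each $(t/K)$-aligned $J'\subseteq J$ of length at most $Kt$, estimate the LCS of the sub-block with $y_{J'}$. To do so, run Theorem~\ref{thm:estimate} with length bound $Kt$ a total of $O(\log n)$ times and take the median. Then use dynamic programming to choose ordered intervals for the sub-blocks that maximize the sum of the estimates.

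We have $\log\log(Kt)\ge\lambda-\log r\ge\lambda/2$. So with high probability, every estimate has error at most $O(\lambda^{-1/4})$ times the true value, plus $Kte^{-\lambda^3/8}\le t/K$. The additive errors of an assignment therefore sum to at most $N/K$.

Some available assignment loses at most $2N/K$ of the old value. Indeed, cut each old interval according to an optimal matching, round the cut points to multiples of $t/K$, and replace each interval longer than $Kt$ by an empty one. Rounding loses at most $t/K$ for each of the $N/t$ sub-blocks. There are at most $N/(Kt)$ long intervals, and each loses at most $t$. Thus one step multiplies the value by at least $1-O(\lambda^{-1/4})$ and subtracts at most $4N/K$.

When $t=B$, compute an exact LCS for each block and its interval, and output the concatenation. Its length is at least $(1-O(r\lambda^{-1/4}))\LCS(x,y)-4rN/K$, and $4rN/K\le ne^{-\lambda^2}$.

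Each step makes $O((N/t)BK^4\log n)$ calls, each taking time $(Kt)^{1+O(\lambda^{-1/4})}$, and these dominate the dynamic programming. The exact computations take time $O(NKB)$. The total is $n^{1+O(\lambda^{-1/8})}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $a\in\{0,1\}$, let $m_a$ be the smaller of the numbers of occurrences of $a$ in $x$ and in $y$. Let $m=m_0+m_1$ and $L=\LCS(x,y)$. Then $m/2\le L\le m$, and we may assume $m\ge1$.

Apply Lemma~\ref{lem:sparse} to each string, with this $m$ and $\eps=\lambda^{-1/4}$. We get subsequences $x'$ and $y'$ whose larger length $n'$ satisfies $n'\le n$ and $n'\le me^{O(\lambda^{7/4})}$. The guarantee for $y'$, applied to an LCS of $x$ and $y$, gives $\LCS(x,y')\ge(1-\eps)L$. The guarantee for $x'$, applied to an LCS of $x$ and $y'$, then gives $\LCS(x',y')\ge(1-\eps)^2L$.

If $n'\le\sqrt n$, compute an LCS of $x'$ and $y'$ exactly in time $O(n)$. Otherwise run Theorem~\ref{thm:dense} on them with length bound $n'$. Since $\log\log n'\ge\lambda-1$, its additive error is at most
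\[
m\,e^{O(\lambda^{7/4})-(\lambda-1)^2}\le\eps L.
\]
In both cases we obtain, in time $n^{1+O(\lambda^{-1/8})}$, a common subsequence of $x$ and $y$ whose length is with high probability at least $(1-O(\lambda^{-1/8}))L$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:q}]
For each of the $\binom q2$ pairs of symbols, delete all other symbols from both strings and run Theorem~\ref{thm:main}. Output the longest result. The two most frequent symbols of an LCS make up at least a $2/q$ fraction of it.
\end{proof}

\section{Conclusion and open questions}

Theorem~\ref{thm:main} determines the best ratio for randomized almost-linear time algorithms on binary strings. Several neighboring questions remain.
\begin{itemize}
\item Is there an almost-linear time approximation scheme for every fixed alphabet size? By Theorem~\ref{thm:dense}, only inputs with a short LCS are left. Lemma~\ref{lem:weak} uses that deleting one symbol from a binary string leaves a constant string, and it does not extend directly.
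\item For fixed $\eps$, can a $(1-\eps)$-approximation of binary LCS be found in time $n\cdot\operatorname{polylog}n$?
\item What ratio is possible deterministically? Lemma~\ref{lem:sparse} uses no randomness, so for a constant ratio it suffices to treat inputs whose LCS is at least $n/\operatorname{polylog}n$. Sufficiently accurate deterministic algorithms are known to imply circuit lower bounds \cite{AR18}.
\item He and Li \cite{HL23} also asked for a constant-factor approximation of the directed edit distance $|x|-\LCS(x,y)$ in almost-linear time. For binary strings, Theorem~\ref{thm:main} gives additive error $o(|x|)$, and hence a $(1+o(1))$-approximation when this distance is $\Omega(|x|)$. Can much smaller distances be handled?
\end{itemize}

\end{document}
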